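\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\ii}{{\rm i}}
\newcommand{\pa}{\partial}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\sH}{\mathsf H}
\newcommand{\tn}{\mathtt n}
\newcommand{\tb}{\mathtt b}
\newcommand{\De}{{\rm D}_e}
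\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Almost global existence for DNLS on flat tori]{Quartic lifespan and almost global existence for derivative Schr\"odinger equations on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of size $\e$ of Hamiltonian Schr\"odinger equations with one derivative in the nonlinearity, on flat tori of any dimension. For quadratic nonlinearities and almost every mass, Feola and Montalto obtained a lifespan of order $\e^{-2}$. For the same equations on almost every torus, we prove that the lifespan is at least of order $\e^{-4}$ for all small regular data, and that it exceeds every power of $\e^{-1}$ for almost every smooth initial profile. If a typical convolution potential is added, almost global existence holds for all small regular data on every flat torus. High Sobolev norms stay bounded on these time scales.

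The proofs rest on a smooth Sobolev weight which is exactly constant along high frequency quasi-resonances. With this weight, every term of the modified energy that contains a small divisor is smoothing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the lifespan of small solutions of
\begin{equation}\label{main}
\ii\pa_t u=(-\Delta_g+m)u+V*u+Q(u,\bar u)\,,\qquad x\in\T^d=(\R/2\pi\Z)^d\,,\quad d\ge1\,.
\end{equation}
Here $m>0$, $\Delta_g={\rm div}(G\nabla)$ with $G$ real, symmetric and positive definite, and $V*$ is a Fourier multiplier with bounded real symbol $(V_j)_{j\in\Z^d}$. The case of main interest is $V=0$. Writing $(\xi;k):=G\xi\cdot k$ and $|\xi|_g^2:=(\xi;\xi)$, the linear frequencies are
\[
\omega_j:=|j|_g^2+m+V_j\,.
\]
The nonlinearity is the gradient $Q=\nabla_{\bar u}\int_{\T^d}f\,dx$ associated with a density
\begin{equation}\label{density}
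f(u,\nabla u)=f_0(u)+2\,{\rm Re}\sum_{l=1}^d f_l(u)\,\pa_{x_l}u\,,
\end{equation}
where $f_0\in C^\infty(\C;\R)$ and $f_l\in C^\infty(\C;\C)$ in the real sense, with $f_0=O(|u|^3)$ and $f_l=O(|u|^2)$ at the origin. The equations of Feola and Montalto \cite{FM} are exactly those for which $V=0$ and $f$ is a homogeneous cubic polynomial.

We call $G$ \emph{Diophantine} if, for some $c,\tau>0$,
\begin{equation}\label{DG}
|\tr(GS)|\ge c|S|^{-\tau}\quad\text{for every symmetric integer matrix }S\ne0\,.
\end{equation}
Almost every $G$ is Diophantine. For an integer $r\ge2$ we consider the following non-resonance condition.
\begin{itemize}
\item[$({\rm NR}_r)$] There are $c,\tau>0$ such that, if $3\le n\le r+1$, $j_i\in\Z^d$, $\s_i=\pm1$ and $\sum_{i=1}^n\s_ij_i=0$, then
\[
\Big|\sum_{i=1}^n\s_i\omega_{j_i}\Big|\ge c\,\big(\max_i\la j_i\ra\big)^{-\tau}\,,
\]
unless the $(j_i,\s_i)$ can be grouped into pairs $(j,+),(j,-)$.
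\end{itemize}
Let $\|\cdot\|_s$ be the norm of $H^s(\T^d;\C)$ and let $I_j(u):=|\widehat u(j)|^2$ be the actions. Our first result holds for all small data.

\begin{theorem}\label{thm1}
Assume $({\rm NR}_r)$. There are $\rho,\e_0,\mathtt c>0$ with the following property. If $s\ge\rho$, $u_0\in H^s$ and $\e:=\|u_0\|_\rho\le\e_0$, then \eqref{main} has a unique solution $u\in C^0([-T,T];H^s)$ with $u(0)=u_0$, where $T:=\mathtt c\,\e^{-r}$. For $|t|\le T$ it satisfies
\begin{gather}
\|u(t)\|_s\le C_s\|u_0\|_s\,,\label{est1}\\
\sum_{j\in\Z^d}\la j\ra^{2(s-\rho)}\big|I_j(u(t))-I_j(u_0)\big|\le C_s\,(\e+\e^r|t|)\,\|u_0\|_s^2\,.\label{est2}
\end{gather}
Condition $({\rm NR}_r)$ holds in each of the following cases.
\begin{itemize}
\item[(i)] $r=2$: $V=0$, every $G$, almost every $m$.
\item[(ii)] $r=4$: $V=0$, every Diophantine $G$, almost every $m$. Alternatively: $V=0$, every $m$, almost every $G$.
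\item[(iii)] Every $r$: every $G$ and $m$, almost surely for $V_j=\la j\ra^{-b}x_j$, where $b\ge0$ and the $x_j$ are independent and uniformly distributed in $[-1,1]$.
\end{itemize}
\end{theorem}

Our second result gives almost global existence without a potential.

\begin{theorem}\label{thm2}
Let $V=0$, let $G$ be Diophantine, and assume that the quadratic part of $Q$ is not identically zero. For almost every $m>0$ there is a set $\mathcal G\subset C^\infty(\T^d;\C)$ with the following properties.
\begin{itemize}
\item[(a)] Every random smooth function whose Fourier coefficients are independent, each with a density on $\C$, belongs to $\mathcal G$ almost surely.
\item[(b)] For all $\phi\in\mathcal G$ and $r,s\ge0$ there are $\e_0,C>0$ such that, for $0<\e\le\e_0$, the solution of \eqref{main} with $u(0)=\e\phi$ exists and is smooth for $|t|\le\e^{-r}$, and on this interval
\begin{equation}\label{est3}
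\sum_{j\in\Z^d}\la j\ra^{2s}\big|I_j(u(t))-I_j(\e\phi)\big|\le C\e^3\,.
\end{equation}
In particular $\|u(t)\|_s^2=\|u(0)\|_s^2+O(\e^3)$.
\end{itemize}
\end{theorem}

\noindent
We add a few remarks on these statements.

Case (i) of Theorem \ref{thm1} contains the main theorem of \cite{FM}. For the same equations on almost every torus, case (ii) replaces $\e^{-2}$ by $\e^{-4}$. Theorem \ref{thm2} replaces it by an arbitrary power for almost every profile, and its assumption on $Q$ holds for every nonlinear equation considered in \cite{FM}. As in that paper, $\rho$, $\e_0$ and $\mathtt c$ in Theorem \ref{thm1} do not depend on $s$, so the high norm of the datum need not be small.

To our knowledge, Theorem \ref{thm1}(iii) and Theorem \ref{thm2} are the first almost global existence results for an equation with an unbounded nonlinearity on a torus of dimension $d\ge2$, including the square torus in the first case. The set $\mathcal G$ is explicit and depends only on the actions (Definition \ref{def:G}). Property (a) applies to any Gaussian series $\sum c_jg_je^{\ii j\cdot x}$ with rapidly decreasing $c_j\ne0$.

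Some restriction on $G$, $V$ or the data is needed to reach these times in the class \eqref{density}. For $f=|u|^4/2$ and $V=0$ on the square torus $\T^2$, the solutions of \cite{CKSTT} violate \eqref{est1} by the time $\e^{-2}\log\e^{-1}$; see the discussion in \cite{BC}. For $f=|u|^6/3$ and $V=0$, the solutions of \cite{GT} depend on one variable, so they exist on every flat torus, and they exchange a fixed fraction of their actions in a time of order $\e^{-4}$. Hence \eqref{est2} cannot hold with $r>4$ in case (ii). We do not claim that $\e^{-4}$ is optimal as a time of existence. Nonlinearities with two derivatives are not covered by our method.

\vspace{0.5em}
\noindent{\bf Related literature.}

\vspace{0.2em}
\noindent\emph{Semilinear equations.} Almost global existence was first obtained under small divisor estimates involving only the third largest index; see \cite{BG}. Under the weak estimates of $({\rm NR}_r)$, which are the natural ones on irrational tori, it was proved by Bambusi, Feola and Montalto \cite{BFM}, using the cluster decomposition of Bourgain \cite{Bou99} and Berti--Maspero \cite{BM}. Extensions to other manifolds are given in \cite{BFLM,BBGI}. All these results require a bounded nonlinearity. Theorem \ref{thm1}(iii) is the counterpart with derivatives of the result of \cite{BFM} on Schr\"odinger equations.

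\vspace{0.2em}
\noindent\emph{Unbounded nonlinearities.} Arbitrary polynomial times are known on the circle \cite{YZ,BD,FI} and for Klein--Gordon equations on spheres \cite{Del}. On tori of dimension $d\ge2$ the known results reach a fixed power of $\e^{-1}$. Besides \cite{FM}, we mention Feola, Gr\'ebert and Iandoli \cite{FGI}, who obtain $\e^{-4}$ for certain quasi-linear perturbations of the cubic equation on the square torus with a convolution potential. For gravity-capillary water waves, Ionescu and Pusateri \cite{IP} obtained $\e^{-5/3+}$, and Feola, Montalto and Murgante \cite{FMM} recently reached $\e^{-2}$. The linear theory with unbounded time dependent perturbations is due to Bambusi, Langella and Montalto \cite{BLM}.

\vspace{0.2em}
\noindent\emph{Equations without external parameters.} The use of the initial actions to modulate the frequencies goes back to Bourgain \cite{Bou00}. It was developed in dimension one by Bernier, Faou and Gr\'ebert \cite{BFG} and by Bernier and Gr\'ebert \cite{BGkdv}. The closest result to Theorem \ref{thm2} is that of Bernier and Camps \cite{BC}, for the semilinear equation with nonlinearity $F(|u|^2)u$ on non-rectangular tori. Neither result contains the other: we allow derivatives, but we need a quadratic term. This term makes the modulated frequencies less degenerate, as happens for the Schr\"odinger--Poisson equation in \cite{BFG}.

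\vspace{0.5em}
\noindent{\bf Scheme of the proof and plan of the paper.}
We never change variables in the equation. Normal forms are used only as identities between polynomials, in order to produce a modified energy. The classes of polynomials in Section \ref{sec:setting} are a variant of those of Delort and Szeftel \cite{DS}, with a bound on one finite difference. This bound is enough to compensate the derivative in $Q$.

The main tool, built in Section \ref{sec:tech}, is a smooth function $p(\xi)\sim\la\xi\ra$ such that $p(\xi+k)=p(\xi)$ when $\xi$ is large, $|k|\lesssim|\xi|^\gamma$ and $|(\xi;k)|\lesssim|\xi|^\delta$. Here $\delta$ is close to $1$ and $\gamma$ is small. These resonant regions are those of \cite{BLM,FM}. We obtain $p$ from a mollified maximum over lattice subspaces, a device borrowed from Graf's work on $N$-body scattering \cite{Graf}. We then measure regularity by $\cN_s=\sum p(j)^{2s}I_j$.

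In Section \ref{sec:high} we remove the monomials whose divisor is larger than the $\delta$-th power of their largest frequency. Each step loses only $1-\delta$ derivatives, and the first bracket with $\cN_s$ gains one. The remaining monomials lie in a Lie algebra $\cZ$ whose bracket with $\cN_s$ is smoothing of any order, for $s$ large. Inside $\cZ$ any polynomial loss of derivatives is therefore harmless. In Section \ref{sec:BNF} we use this freedom twice: to divide by the linear frequencies, and then by the frequencies modulated by the initial actions. Section \ref{sec:energy} contains the energy estimates, and Appendix \ref{app} the small divisor bounds.

\section{Functional setting}\label{sec:setting}

We give $\T^d$ its normalized measure, so that $u=\sum\widehat u(j)e^{\ii j\cdot x}$ and $\|u\|_s^2=\sum\la j\ra^{2s}I_j(u)$, with $\la j\ra^2=1+|j|^2$.

\vspace{0.2em}
\noindent{\bf Notation.} The constants in $\lesssim$ and $\sim$ may depend on the equation, on $r$, on the degrees of the polynomials involved and on $s$. They never depend on $\e$ or on the frequencies. The \emph{exponents} denoted by $\nu$, $M$, $N$, $\rho$ never depend on $s$.

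\subsection{Classes of polynomials}
Set $u^+=u$ and $u^-=\bar u$. For $a=(\xi,\s)\in\Z^d\times\{\pm1\}$ let $u_a:=\widehat{u^\s}(\xi)$ and $\bar a:=(-\xi,-\s)$, so that $\overline{u_a}=u_{\bar a}$. For $n\ge2$ let $\cM_n$ be the set of $\ba=(a_1,\dots,a_n)$, $a_i=(\xi_i,\s_i)$, with $\sum\xi_i=0$. We write $u_\ba=\prod u_{a_i}$ and
\[
h(\ba):=\max_i\la\xi_i\ra\,,\qquad \ell(\ba):=\max_{i\ge3}\la\xi_i\ra\,,\qquad
\mu(\ba):=\text{third largest of the }\la\xi_i\ra\,,
\]
with $\ell=\mu=1$ if $n=2$. One has $\mu\le\ell$, with equality after a permutation. Since $\sum\xi_i=0$, the two largest $\la\xi_i\ra$ are comparable, and
\begin{equation}\label{hl}
\min\{\la\xi_1\ra,\la\xi_2\ra\}\gtrsim h/\ell\,.
\end{equation}
For $e\in\Z^d$ with $|e|=1$, let $T_e\ba$ be obtained from $\ba$ by replacing $(\xi_1,\xi_2)$ with $(\xi_1+e,\xi_2-e)$. This preserves $\ell$ and changes $h$ by at most $1$. We set $\De F_\ba:=F_{T_e\ba}-F_\ba$.

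A \emph{form} of degree $n\ge 2$ is a symmetric function $\ba\mapsto F_\ba\in\C$ on $\cM_n$, bounded by a constant times a power of $h$. We identify it with the function $F(u)=\sum F_\ba u_\ba$ on $C^\infty(\T^d;\C)$. A \emph{polynomial} is a finite sum of forms, and $\cP$ is the space of polynomials. If $\psi$ is a symmetric function on the sets $\cM_n$, then $\psi F$ denotes the polynomial with coefficients $\psi_\ba F_\ba$.

\begin{definition}{\bf (Orders).}\label{def:orders}
Let $\alpha\in\R$. A form $F$ belongs to $\cP^\alpha$ if $|F_\ba|\lesssim h^\alpha\ell^\nu$ for some $\nu\ge0$. It belongs to $\cS^\alpha$ if in addition $|\De F_\ba|\lesssim h^{\alpha-1/2}\ell^\nu$ for all $e$. A polynomial belongs to a class if all its homogeneous components do.
\end{definition}

By symmetry, the first bound is equivalent to $|F_\ba|\lesssim h^\alpha\mu^\nu$. Clearly $\cP^{\alpha-1/2}\subset\cS^\alpha$, and $\psi F\in\cS^{\alpha+\alpha'}$ if $\psi\in\cS^\alpha$ and $F\in\cS^{\alpha'}$. When a form depends on $s$, membership in a class is always understood with $\nu$ independent of $s$.

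The Hamiltonian of \eqref{main} has the Taylor expansion $H_2+P_3+P_4+\cdots$, where $H_2=\sum\omega_jI_j$. By \eqref{density}, for fixed signs the coefficients of $P_n$ are affine functions of $(\xi_1,\dots,\xi_n)$. Hence $P_n\in\cS^1$.

\begin{lemma}{\bf (Tame estimate).}\label{lem:tame}
If $s,\nu\ge0$ and $\rho\ge\nu+d$, then
\[
\sum_{\xi_1+\dots+\xi_n=0}h^{2s}\mu^\nu\prod_{i=1}^n|\widehat{v_i}(\xi_i)|\lesssim\sum_{i<l}\|v_i\|_s\|v_l\|_s\prod_{k\ne i,l}\|v_k\|_\rho\,.
\]
\end{lemma}
\begin{proof}
Where $\xi_i,\xi_l$ are the two largest frequencies, $h^{2s}\mu^\nu\lesssim\la\xi_i\ra^s\la\xi_l\ra^s\prod_{k\ne i,l}\la\xi_k\ra^\nu$. Apply Young's inequality with two factors in $\ell^2$ and the others in $\ell^1$.
\end{proof}

\begin{lemma}{\bf (Transport estimate).}\label{lem:transport}
Let $s\ge1$, and let $F$ be a form of degree $n$ with
\begin{equation}\label{hyp:transport}
|F_\ba|\lesssim h^{2s}\ell^\nu\,,\qquad|\De F_\ba|\lesssim h^{2s-1}\ell^\nu\,.
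\end{equation}
Let $\rho\ge\nu+d+1$. Let $v,\beta_0:\T^d\to\C$ and $\beta:\T^d\to\R^d$ be smooth, with $\|v\|_\rho\lesssim1$ and $\|\beta\|_{s'}+\|\beta_0\|_{s'}\lesssim\|v\|_{s'}$ for $s'=\rho$ and $s'=s$. Then
\[
\big|dF(v)[\beta\cdot\nabla v+\beta_0]\big|\lesssim\|v\|_s^2\,.
\]
\end{lemma}
\begin{proof}
The term $\beta_0$ is covered by Lemma \ref{lem:tame}. Since $\beta$ is real, $(\beta\cdot\nabla v)^\s=\beta\cdot\nabla v^\s$. Omitting the signs from the arguments of $F$, we get
\begin{gather*}
dF(v)[\beta\cdot\nabla v]=\ii\sum_{\s_1,\dots,\s_n}\ \sum_{k+\xi_1+\dots+\xi_n=0}\widehat\beta(k)\cdot\mathtt m\,\prod_{i=1}^nv_{a_i}\,,\\
\mathtt m:=\sum_{i=1}^n\xi_i\,F(\xi_1,\dots,\xi_i+k,\dots,\xi_n)\,.
\end{gather*}
Let now $h$ and $\mu$ refer to the $n+1$ frequencies $k,\xi_1,\dots,\xi_n$. By Lemma \ref{lem:tame} it suffices to prove $|\mathtt m|\lesssim h^{2s}\mu^{\nu+1}$. Up to a permutation there are two cases.

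If the two largest frequencies are $\xi_1,\xi_2$, the terms with $i\ge3$ obey this bound. The first two add up to
\[
\xi_1\big(F(\xi_1+k,\xi_2,\dots)-F(\xi_1,\xi_2+k,\dots)\big)+(\xi_1+\xi_2)F(\xi_1,\xi_2+k,\dots)\,.
\]
The difference is a sum of $O(\mu)$ increments $\De F$, each of size $O(h^{2s-1}\mu^\nu)$, and $|\xi_1+\xi_2|\lesssim\mu$. The bound follows.

If the two largest are $k,\xi_1$, then in each term with $i\ge2$ we have $|\xi_i|\le\mu$, and at most two arguments of $F$ exceed $\mu$. These terms obey the bound. In the term $i=1$ all arguments of $F$ are $O(\mu)$, so it is $O(h\mu^{2s+\nu})=O(h^{2s}\mu^{\nu+1})$.
\end{proof}

\subsection{Poisson brackets}
With $\pa_a=\pa/\pa u_a$, we set
\[
\{F,F'\}:=-\ii\sum_{a=(\xi,\s)}\s\,\pa_aF\,\pa_{\bar a}F'\,.
\]
For real $F'$ this is the derivative of $F$ along the vector field $-\ii\nabla_{\bar u}F'$. Given $\ba\in\cM_n$ and a real sequence $b=(b_j)$ of polynomial growth, define
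\[
\tn_j(\ba):=\sum_{i:\ \s_i\xi_i=j}\s_i\,,\qquad[b](\ba):=\sum_j\tn_j(\ba)\,b_j\,,\qquad J_b:=\sum_jb_jI_j\,.
\]
Then
\begin{equation}\label{diag}
\{J_b,F\}=\ii\,[b]\,F\,.
\end{equation}
We write $\Omega:=[\omega]$. We call $\ba$ \emph{resonant} if $\Omega(\ba)=0$, and \emph{trivial} if all $\tn_j(\ba)$ vanish, that is, if $u_\ba$ is a product of actions. Condition $({\rm NR}_r)$ says that $|\Omega|\gtrsim h^{-\tau}$ on the nontrivial elements of $\cM_3,\dots,\cM_{r+1}$.

If $F,F'$ are forms of degrees $n_1,n_2$, then $\{F,F'\}$ has degree $n=n_1+n_2-2$. Its coefficient at $\ba\in\cM_n$ is a fixed linear combination of the products
\begin{equation}\label{contraction}
F_\bb\,F'_{\bb'}\,,\qquad\bb=(\ba_\cI,c)\,,\quad\bb'=(\ba_{\cI^c},\bar c)\,,\quad c=\Big(-\sum_{i\in\cI}\xi_i,\ \s\Big)\,,
\end{equation}
where $\cI\subset\{1,\dots,n\}$, $|\cI|=n_1-1$ and $\s=\pm1$. Note that
\begin{equation}\label{additive}
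[b](\ba)=[b](\bb)+[b](\bb')\,.
\end{equation}

\begin{lemma}{\bf (Brackets).}\label{lem:bracket}
In \eqref{contraction} one has $h(\bb),h(\bb')\lesssim h(\ba)$ and $\mu(\bb),\mu(\bb')\lesssim\mu(\ba)$. For $\alpha,\alpha'\ge0$,
\[
\{\cP^\alpha,\cP^{\alpha'}\}\subset\cP^{\alpha+\alpha'}\,,\qquad\{\cS^\alpha,\cS^{\alpha'}\}\subset\cS^{\alpha+\alpha'}\,.
\]
The exponent $\nu$ of the bracket can be taken to be one plus the sum of the exponents of the factors. In particular $\cP$ is a Lie algebra.
\end{lemma}
\begin{proof}
The bound on $h$ is clear. If $\cI$ contains both or neither of the two largest frequencies of $\ba$, then the frequency of $c$ is $O(\mu(\ba))$. If it contains exactly one, then only this one and $c$ can exceed $\mu(\ba)$ in $\bb$. In all cases $\mu(\bb)\lesssim\mu(\ba)$, and likewise for $\bb'$. The first inclusion follows.

For the second, apply $T_e$ to $\ba$ in \eqref{contraction}. If $\cI\cap\{1,2\}=\emptyset$, then $\bb$ does not change. Otherwise two entries of $\bb$ are shifted by $e$ and $-e$: either $a_1$ and $a_2$, or one of these and $c$. The other entries of $\bb$ are $O(\ell(\ba))$, and $h(\bb)\gtrsim h(\ba)/\ell(\ba)$ by \eqref{hl}. So the increment of $F_\bb$ is
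\[
\lesssim h(\bb)^{\alpha-1/2}\ell(\ba)^\nu\lesssim h(\ba)^{\alpha-1/2}\ell(\ba)^{\nu+1/2}\,.
\]
The same argument applies to $F'_{\bb'}$, and the discrete Leibniz rule concludes the proof.
\end{proof}

\subsection{The Cauchy problem}\label{sec:cauchy}
In the gradient of \eqref{density} the terms containing $\nabla\bar u$ cancel, and \eqref{main} becomes
\begin{equation}\label{transport}
\pa_tu=-\ii\,\omega(D)u+B(u)\cdot\nabla u+B_0(u)\,,\qquad B_l:=2\,{\rm Im}\,\pa_{\bar u}f_l\,,\quad B_0:=-\ii\pa_{\bar u}f_0\,.
\end{equation}
The vector $B=(B_1,\dots,B_d)$ is real. The operator $\ii\omega(D)$ is a skew-adjoint Fourier multiplier, so it drops out of every $H^s$ energy identity. The classical theory of symmetric hyperbolic systems \cite[Ch.~16, \S1]{Tay} therefore applies unchanged and gives the following facts.

For $u_0\in H^s$, $s>d/2+1$, there is a unique maximal solution, continuous with values in $H^s$. It can be continued, with the same regularity, as long as its $C^1(\T^d)$ norm stays bounded. Two solutions bounded in $H^s$ satisfy $\|u(t)-u'(t)\|_0\le e^{C|t|}\|u(0)-u'(0)\|_0$.

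\section{Technical lemmata}\label{sec:tech}

From now on $r\ge2$ is fixed, and
\begin{equation}\label{param}
\kappa:=\frac1{2r}\,,\qquad\delta:=1-\kappa\,,\qquad\gamma:=\frac{\kappa}{8d(d+1)}\,.
\end{equation}

\subsection{A weight adapted to the resonances}

\begin{lemma}{\bf (The weight).}\label{lem:weight}
There is an even smooth function $p:\R^d\to[1,\infty)$ such that
\begin{equation}\label{psymbol}
p(\xi)\sim\la\xi\ra\,,\qquad|\nabla p(\xi)|\lesssim1\,,\qquad|\nabla^2p(\xi)|\lesssim\la\xi\ra^{-1/2}\,,
\end{equation}
and with the following property. For every $C_0>0$ and all sufficiently large $|\xi|$,
\begin{equation}\label{pinv}
k\in\Z^d\,,\quad|k|\le C_0|\xi|^\gamma\,,\quad|(\xi;k)|\le C_0|\xi|^\delta\quad\Longrightarrow\quad p(\xi+k)=p(\xi)\,.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: one dyadic scale.} Let $\lambda$ be large, and set
\[
K:=\lambda^{2\gamma}\,,\qquad\varrho_i:=\lambda^{(1+\delta)/2}K^{(d+1)i}\,,\quad i=0,\dots,d\,.
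\]
By \eqref{param}, $\varrho_d=\lambda^{(3+\delta)/4}=o(\lambda)$. Consider the subspaces $L\subset\R^d$ spanned by integer vectors of length at most $K$, including $L=\{0\}$. Let $\pi_L$ be the projection onto $L$ which is orthogonal for $(\cdot\,;\cdot)$. Define
\begin{equation}\label{graf}
\Phi_\lambda(\xi):=\max_L\big(|\xi-\pi_L\xi|_g^2+\varrho_{\dim L}^2\big)=|\xi|_g^2+\max_L\big(\varrho_{\dim L}^2-|\pi_L\xi|_g^2\big)\,.
\end{equation}
This function is even, it satisfies $0\le\Phi_\lambda-|\xi|_g^2\le\varrho_d^2$, and its Lipschitz constant on $\{|\xi|\lesssim\lambda\}$ is $O(\lambda)$.

Let $k\in\Z^d$ satisfy $|k|\le K$ and $|(\xi;k)|\le\varrho_0$. We claim that every maximizer $L$ in \eqref{graf} contains $k$. Let $i=\dim L$. Comparison with $\{0\}$ gives $|\pi_L\xi|_g\le\varrho_i$. Suppose that $k\notin L$, and set $L'=L+\R k$ and $k'=k-\pi_Lk$. The Euclidean Gram determinant of independent integer vectors is at least $1$, so the Euclidean distance from $k$ to $L$ is at least $K^{-i}$. Hence $|k'|_g\gtrsim K^{1-d}$. Moreover $|(\xi;k')|=|(\xi;k)-(\pi_L\xi;k)|\lesssim K\varrho_i$. Therefore, for $\lambda$ large,
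\[
|\pi_{L'}\xi|_g^2-|\pi_L\xi|_g^2=\frac{(\xi;k')^2}{|k'|_g^2}\le CK^{2d}\varrho_i^2<\varrho_{i+1}^2-\varrho_i^2\,.
\]
So $L'$ gives a strictly larger value than $L$, a contradiction. This proves the claim.

For $L\ni k$ the function $\xi-\pi_L\xi$ is invariant under translation by $k$. Thus
\begin{equation}\label{Phiinv}
\Phi_\lambda(\xi+k)=\Phi_\lambda(\xi)\quad\text{if }k\in\Z^d,\ |k|\le K,\ |(\xi;k)|\le\varrho_0,\ |(\xi+k;k)|\le\varrho_0\,.
\end{equation}

\emph{Step 2: smoothing and summation.} Let $\widetilde\Phi_\lambda$ be the convolution of $\Phi_\lambda$ with an even mollifier at scale $\lambda^{1/2}$, supported in $\{|y|\le\lambda^{1/2}\}$. For $\lambda\ge\lambda_0$ we have
\[
\big|\widetilde\Phi_\lambda(\xi)-|\xi|_g^2\big|\le\varrho_d^2+C\lambda\le\lambda^2/8\qquad\text{on }\R^d\,.
\]
On $\{|\xi|\lesssim\lambda\}$ we have $|\nabla\widetilde\Phi_\lambda|\lesssim\lambda$ and $|\nabla^2\widetilde\Phi_\lambda|\lesssim\lambda^{1/2}$. Take $\varphi\in C_c^\infty((1/4,6);[0,1])$ equal to $1$ on $[1/2,5]$, and set
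\[
p(\xi):=1+\sum_{\lambda\in2^{\mathbb N},\ \lambda\ge\lambda_0}\lambda\,\varphi\big(\lambda^{-2}\widetilde\Phi_\lambda(\xi)\big)\,.
\]
The term of index $\lambda$ is supported in $\{\lambda/3\le|\xi|_g\le3\lambda\}$ and equals $\lambda$ on $\{\lambda\le|\xi|_g\le2\lambda\}$. This gives \eqref{psymbol}.

In \eqref{pinv} only the terms with $\lambda\sim|\xi|$ matter. For these, and for $|\xi|$ large, we have $|k|\le K$. Also, for $|y|\le\lambda^{1/2}$,
\[
|(\xi-y;k)|+|(\xi+k-y;k)|\lesssim\lambda^\delta+\lambda^{1/2+\gamma}=o(\varrho_0)\,.
\]
By \eqref{Phiinv}, $\widetilde\Phi_\lambda(\xi+k)=\widetilde\Phi_\lambda(\xi)$, and \eqref{pinv} follows.
\end{proof}

For $s\ge1$ we define
\[
\cN_s(u):=\sum_jp(j)^{2s}I_j(u)\sim\|u\|_s^2\,,\qquad W_s(\ba):=[p^{2s}](\ba)=\sum_i\s_i\,p(\xi_i)^{2s}\,.
\]

\subsection{Large and small divisors}
Fix $\eta\in C^\infty(\R;[0,1])$ with $\eta(y)=0$ for $|y|\le1$ and $\eta(y)=1$ for $|y|\ge2$. On $\cM_n$, $n\ge3$, set
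\[
\psi:=\eta\big(\Omega/h^\delta\big)\,,
\]
with the convention that $\psi/\Omega=0$ where $\Omega=0$.

\begin{lemma}{\bf (The cut-off).}\label{lem:cutoff}
For every $s\ge1$,
\begin{equation}\label{cut1}
\psi\in\cS^0\,,\qquad\psi/\Omega\in\cS^{-\delta}\,,\qquad W_s\psi/\Omega\in\cS^{2s-1-\delta}\,.
\end{equation}
Moreover $|W_s|\lesssim\mu^{2s/\gamma}$ on the set $\{\psi\ne1\}$.
\end{lemma}
\begin{proof}
All these functions are symmetric. We always have $|\psi|\le1$, $|\psi/\Omega|\le h^{-\delta}$ and $|W_s|\lesssim h^{2s}$.

\emph{Case $\s_1=\s_2$.} Let $c>0$ be small. If $\ell\ge ch$, the three bounds just stated imply the estimates required by \eqref{cut1}, with $\nu=2$. If $\ell<ch$, then $h>1/c$ and $|\xi_1|\sim|\xi_2|\sim h$. Thus $|\Omega|\sim h^2$ and $\psi=1$, both at $\ba$ and at $T_e\ba$. Since $|\De\Omega|\lesssim h$ and $|\De W_s|\lesssim h^{2s-1}$, the functions $1/\Omega$ and $W_s/\Omega$ are $O(h^{-2})$ and $O(h^{2s-2})$, with increments $O(h^{-3})$ and $O(h^{2s-3})$. This is more than is required.

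\emph{Case $\s_1=-\s_2$.} Write $\xi=\xi_1$, $k=\xi_3+\dots+\xi_n$ and $w=p^{2s}$. Then $-\xi_2=\xi+k$ and $|k|\lesssim\ell$, and $T_e$ shifts $\xi$ by $e$ and fixes $k$. As $V$ is bounded and $w$ is even,
\begin{equation}\label{opposite}
\begin{aligned}
\Omega&=-\s_1\big(2(\xi;k)+|k|_g^2\big)+\sum_{i\ge3}\s_i|\xi_i|_g^2+O(1)\,,\\
W_s&=\s_1\big(w(\xi)-w(\xi+k)\big)+\sum_{i\ge3}\s_iw(\xi_i)\,.
\end{aligned}
\end{equation}
By \eqref{psymbol}, $|\nabla w|\lesssim\la\xi\ra^{2s-1}$ and $|\nabla^2w|\lesssim\la\xi\ra^{2s-3/2}$. Hence
\[
|\Omega|\lesssim h\ell\,,\qquad|\De\Omega|\lesssim\ell\,,\qquad|W_s|\lesssim h^{2s-1}\ell\,,\qquad|\De W_s|\lesssim h^{2s-3/2}\ell\,.
\]
So $y:=\Omega/h^\delta$ satisfies $|\De y|\lesssim h^{-\delta}\ell$. The functions $\eta(y)$ and $\eta(y)/y$ are bounded and Lipschitz on $\R$, and $\psi/\Omega=h^{-\delta}\eta(y)/y$. It follows that $|\De\psi|\lesssim h^{-\delta}\ell$ and $|\De(\psi/\Omega)|\lesssim h^{-2\delta}\ell$. Since $\delta\ge1/2$, \eqref{cut1} is proved.

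Finally let $\psi(\ba)\ne1$, so that $|\Omega|\le2h^\delta$. Order the entries so that $\ell=\mu$. If $h$ is bounded or $\mu\ge h^\gamma$, then $|W_s|\lesssim h^{2s}\lesssim\mu^{2s/\gamma}$. Otherwise $h$ is large and $\mu<h^\gamma$. The first case above then shows that $\s_1=-\s_2$. We have $|\xi|\sim h$ and $|k|\lesssim h^\gamma$, and \eqref{opposite} gives $|(\xi;k)|\lesssim h^\delta$. By \eqref{pinv}, $w(\xi)=w(\xi+k)$, so $|W_s|\lesssim\mu^{2s}$.
\end{proof}

\begin{definition}{\bf (The class $\cZ$).}
A polynomial $F$ belongs to $\cZ$ if its components have degree at least $3$ and, for every $s\ge1$, one has $|W_s(\ba)|\lesssim\mu(\ba)^{2s/\gamma}$ on the set $\{F_\ba\ne0\}$.
\end{definition}

This is a condition on the support only. It is preserved under sums, and under multiplication of the coefficients by a symmetric function of polynomial growth.

\begin{lemma}{\bf (Smoothing property).}\label{lem:Z}
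The class $\cZ$ is closed under Poisson brackets. If $F\in\cZ\cap\cP^M$ and $0\le N\le2s$, then
\[
\{\cN_s,F\}\in\cP^{2s-N+M}\,,
\]
with an exponent $\nu$ which depends on $F$ and $N$ but not on $s$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{additive} and the bound on $\mu$ in Lemma \ref{lem:bracket}. For the second, $\{\cN_s,F\}=\ii W_sF$ by \eqref{diag}, and on the support of $F$
\[
|W_s|\lesssim\min\{h,\mu^{1/\gamma}\}^{2s}\le h^{2s-N}\mu^{N/\gamma}\,.\qedhere
\]
\end{proof}

\section{High frequency normal form}\label{sec:high}

After the scaling $u=\e v$, the Taylor expansion of the Hamiltonian modulo $\e^r$ is
\[
\sH:=H_2+\sum_{l=1}^{r-1}\e^lP_{l+2}\,.
\]
In this section and the next, $\e$ is an indeterminate and we compute in the Lie algebra $\cP[\e]/(\e^r)$. Set $\ad_\chi F:=\{F,\chi\}$. For $\chi\in\cP$ and $l\ge1$, the operator $\e^l\ad_\chi$ is a nilpotent derivation. So $\exp(\e^l\ad_\chi)$ is a finite sum, and it is an automorphism with inverse $\exp(-\e^l\ad_\chi)$. No flow is needed to define it.

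\begin{proposition}\label{prop:high}
There are forms $\chi_l$ of degree $l+2$, $1\le l\le r-1$, such that for every $s\ge1$
\begin{equation}\label{chi}
\chi_l\in\cS^{l\kappa}\,,\qquad\{\cN_s,\chi_l\}\in\cS^{2s-1+l\kappa}\,,
\end{equation}
and such that the automorphism $\cT_1:=\exp(\e^{r-1}\ad_{\chi_{r-1}})\cdots\exp(\e\ad_{\chi_1})$ satisfies
\[
\cT_1\sH=H_2+\sum_{l=1}^{r-1}\e^lR_l\,,\qquad R_l\in\cZ\ \text{ of degree }l+2\,.
\]
\end{proposition}
\begin{proof}
Suppose that after $l-1$ steps the Hamiltonian is $H_2+\sum_k\e^kR_k$, where $R_k\in\cS^{\delta+k\kappa}$ has degree $k+2$ for all $k$, and $R_k\in\cZ$ for $k<l$. This holds for $l=1$, since $P_{k+2}\in\cS^1$ and $\delta+\kappa=1$. Define
\[
\chi_l:=\ii\,(\psi/\Omega)\,R_l\,.
\]
By \eqref{diag}, $\{H_2,\chi_l\}=-\psi R_l$ and $\{\cN_s,\chi_l\}=-(W_s\psi/\Omega)R_l$. Thus \eqref{cut1} gives \eqref{chi}, and also $\{H_2,\chi_l\}\in\cS^{\delta+l\kappa}$.

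Apply $\exp(\e^l\ad_{\chi_l})$. The coefficients of $\e^k$ with $k<l$ do not change. The coefficient of $\e^l$ becomes $(1-\psi)R_l$, which belongs to $\cZ$ by Lemma \ref{lem:cutoff}. By Lemma \ref{lem:bracket}, each application of $\e^l\ad_{\chi_l}$ to $\e^kR_k$ or to $\e^l\{H_2,\chi_l\}$ raises the power of $\e$ and the degree by $l$, and the order by $l\kappa$. So the induction hypothesis holds for $l+1$.
\end{proof}

\begin{definition}{\bf (Admissible transformations).}
An automorphism $\cT$ is \emph{admissible} if $\cT=\cT'\cT_1$, where $\cT'$ is a finite product of maps $\exp(\e^l\ad_\theta)$ with $l\ge1$ and $\theta\in\cZ$.
\end{definition}

By Lemma \ref{lem:Z} and \eqref{diag}, for every admissible $\cT$ the coefficients of $\cT\sH-H_2$ belong to $\cZ$.

\section{The Birkhoff normal form steps}\label{sec:BNF}

\subsection{Normal form with respect to the linear frequencies}
We use the following condition, which is implied by $({\rm NR}_r)$: for some $\tau>0$,
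\begin{equation}\label{weak}
\Omega(\ba)\ne0\quad\Longrightarrow\quad|\Omega(\ba)|\gtrsim h(\ba)^{-\tau}\,,\qquad\ba\in\cM_n\,,\ \ 3\le n\le r+1\,.
\end{equation}

\begin{proposition}\label{prop:BNF}
Assume \eqref{weak}. There is an admissible $\cT$ such that
\[
\cT\sH=H_2+\sum_{l=1}^{r-1}\e^lZ_l\,,
\]
where $Z_l\in\cZ$ has degree $l+2$ and is supported on resonant multi-indices. If $r\ge3$ and $\Omega$ does not vanish on $\cM_3$, then $Z_1=0$ and $Z_2$ is the resonant part of
\begin{equation}\label{quartic}
P_4+\tfrac12\{P_3,X\}\,,\qquad X:=\ii P_3/\Omega\,.
\end{equation}
\end{proposition}
\begin{proof}
Start from $\cT_1\sH$. For $l=1,\dots,r-1$ in turn, let $R\in\cZ$ be the current coefficient of $\e^l$; it has degree $l+2$. Apply $\exp(\e^l\ad_\theta)$, where $\theta_\ba=\ii R_\ba/\Omega(\ba)$ if $\Omega(\ba)\ne0$, and $\theta_\ba=0$ otherwise. By \eqref{weak}, $\theta\in\cZ$. This replaces $R$ by its resonant part and leaves the earlier coefficients unchanged.

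By the Baker--Campbell--Hausdorff formula, $\cT=\exp(\e\ad_X+\e^2\ad_{X'})$ modulo $\e^3$, for some forms $X,X'$ of degrees $3,4$. If $\Omega\ne0$ on $\cM_3$, then $P_3+\{H_2,X\}=Z_1=0$, which determines $X$. The coefficient of $\e^2$ is then $P_4+\frac12\{P_3,X\}+\{H_2,X'\}$, and the last term has no resonant part.
\end{proof}

\subsection{Normal form with respect to the modulated frequencies}\label{sec:mod}
In this subsection $V=0$, $G$ is Diophantine, and $m$ satisfies condition \eqref{Dm} of the Appendix. By Lemma \ref{lem:linear}, $({\rm NR}_4)$ holds, and \eqref{weak} holds for every $r$. So, for $r\ge3$, we have $Z_1=0$, and
\[
Z:=Z_2=\tfrac12\sum_{j,k}\Gamma_{jk}I_jI_k\,,\qquad\Gamma_{jk}=\Gamma_{kj}\,,
\]
is a function of the actions. By \eqref{quartic} it is real and independent of $r$. One has
\begin{equation}\label{Theta}
\{Z,u_\ba\}=\ii\,\Theta_\ba(u)\,u_\ba\,,\qquad\Theta_\ba(u):=\sum_kC_k(\ba)I_k(u)\,,\qquad C_k(\ba):=\sum_j\tn_j(\ba)\Gamma_{jk}\,.
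\end{equation}

\begin{definition}{\bf (Non-resonant profiles).}\label{def:G}
$\mathcal G$ is the set of $\phi\in C^\infty(\T^d;\C)$ such that, for every $n$, there are $c,\tau>0$ with
\[
|\Theta_\ba(\phi)|\ge c\,h(\ba)^{-\tau}\qquad\text{for all resonant nontrivial }\ba\in\cM_n\,.
\]
\end{definition}

Fix $\phi\in\mathcal G$ and let $\T_\phi:=\{z:\ I_j(z)=I_j(\phi)\ \text{for all }j\}\subset C^\infty$. We call a polynomial $F$ \emph{$q$-flat} if its differentials of orders $0,\dots,q-1$ vanish at every point of $\T_\phi$. In that case each $\pa_aF$ is $(q-1)$-flat, hence so is $\{F,F'\}$ for every $F'\in\cP$.

\begin{proposition}\label{prop:mod}
Let $\phi\in\mathcal G$, $r\ge3$ and $q\ge1$. There is an admissible $\cT$ such that
\[
\cT\sH=H_2+\e^2Z+\sum_{l=3}^{r-1}\e^l(Z_l'+\mathcal E_l)\,,
\]
where $Z'_l$ is supported on trivial multi-indices and $\mathcal E_l$ is $q$-flat.
\end{proposition}
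\begin{proof}
Start from Proposition \ref{prop:BNF} and treat $l=3,\dots,r-1$ in turn. Throughout, the coefficients of $\e^l$, $l\ge2$, belong to $\cZ$ and are supported on resonant multi-indices; they need not be homogeneous. Let $R$ be the current coefficient of $\e^l$, and let $Z'_l$ be its trivial part. With $\sum'$ denoting the sum over the nontrivial $\ba$ in the support of $R$, set
\[
y_\ba(u):=1-\frac{\Theta_\ba(u)}{\Theta_\ba(\phi)}\,,\qquad
\theta(u):=\ii\,{\sum_\ba}'\,\frac{R_\ba\,u_\ba}{\Theta_\ba(\phi)}\,\big(1+y_\ba(u)+\dots+y_\ba(u)^{q-1}\big)\,.
\]
Expanding the powers of $y_\ba$, we write $\theta$ as a sum of monomials $u_\ba I_{k_1}\cdots I_{k_i}$ with $i<q$. Since $\phi\in\mathcal G$, their coefficients grow polynomially in $h(\ba),k_1,\dots,k_i$. Multiplying a monomial by actions changes neither $\Omega$ nor $W_s$, and does not decrease $\mu$. Hence $\theta\in\cZ$, it is supported on resonant multi-indices, and $\{H_2,\theta\}=0$.

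The function $y_\ba$ commutes with $Z$, and $\Theta_\ba(u)/\Theta_\ba(\phi)=1-y_\ba(u)$. So \eqref{Theta} gives
\[
R+\{Z,\theta\}=Z_l'+\mathcal E_l\,,\qquad\mathcal E_l:={\sum_\ba}'\,R_\ba\,u_\ba\,y_\ba^{\,q}\,.
\]
Each $y_\ba$ vanishes on $\T_\phi$, so $\mathcal E_l$ is $q$-flat.

Apply $\exp(\e^{l-2}\ad_\theta)$. It fixes $H_2$ and adds $\{Z,\theta\}$ to the coefficient of $\e^l$. As $l\ge3$, all its other contributions carry a power of $\e$ larger than $l$. By Lemma \ref{lem:Z} and \eqref{additive}, they belong to $\cZ$ and are supported on resonant multi-indices.
\end{proof}

\section{Energy estimates and proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:energy}

Now $\e\in(0,1]$ is a number. By \eqref{transport}, $v=u/\e$ solves
\begin{equation}\label{scaled}
\pa_tv=-\ii\,\omega(D)v+B(\e v)\cdot\nabla v+\e^{-1}B_0(\e v)\,.
\end{equation}
We identify an element of $\cP[\e]/(\e^r)$ with its representative of degree less than $r$ in $\e$.

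\begin{proposition}{\bf (Modified energy).}\label{prop:energy}
Let $\cT$ be admissible. There is $\rho>d/2+1$ such that the following holds for all $s\ge\rho$ and $\mathtt R>0$. Let
\[
A=\cN_s\qquad\text{or}\qquad A=J_b\ \text{ with }\ |b_j|\le\la j\ra^{2(s-\rho)}\,,
\]
and set $\cD:=\cT^{-1}\{A,\cT\sH\}$. Then the coefficients of $\cD$ belong to $\cP^{2s}$, with $\nu+d\le\rho$. Every smooth solution of \eqref{scaled} with $\|v\|_\rho\le\mathtt R$ on $[0,t]$ satisfies
\begin{equation}\label{energy}
\begin{aligned}
|A(v(t))-A(v(0))|\le{}&C\e\big(\|v(t)\|_{s-1/4}^2+\|v(0)\|_{s-1/4}^2\big)\\
&+\int_0^t\big(|\cD(v(t'))|+C\e^r\|v(t')\|_s^2\big)\,dt'\,.
\end{aligned}
\end{equation}
The constant $C=C(s,\mathtt R)$ and the bounds on $\cD$ are uniform in $b$ and $\e$. The same holds for negative times.
\end{proposition}
\begin{proof}
\emph{Step 1: the coefficients.} Choose $M\ge0$ such that $\cP^M$ contains all the generators $\chi_l$ and $\theta$ of $\cT$, and all the coefficients of $\cT\sH-H_2$. Let $N:=rM+1$. We shall take $\rho\ge N$, so that $|b_j|\le\la j\ra^{2s-N}$. Write
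\[
E:=\cT^{-1}A=\cT_1^{-1}(\cT')^{-1}A=\sum_{l=0}^{r-1}\e^lE_l\,,\qquad E_0=A\,.
\]
For $l\ge1$, $E_l$ is a linear combination of iterated brackets $\{\cdots\{A,g_1\},\dots,g_k\}$ with $1\le k\le r-1$. Here the $g_i$ are generators, and those in $\cT'$ come first. There are two possibilities.

Suppose that $A=\cN_s$ and all the $g_i$ come from $\cT_1$, say $g_i=\chi_{l_i}$ with $\sum l_i=l$. By \eqref{chi} and Lemma \ref{lem:bracket}, the bracket belongs to $\cS^{2s-1+l\kappa}\subset\cS^{2s-1/2}$.

Otherwise either $A=J_b$, or $A=\cN_s$ and $g_1\in\cZ$. Then $\{A,g_1\}\in\cP^{2s-N+M}$, by \eqref{diag} or by Lemma \ref{lem:Z}. By Lemma \ref{lem:bracket}, the iterated bracket belongs to $\cP^{2s-N+kM}\subset\cP^{2s-1}\subset\cS^{2s-1/2}$.

Thus $E_l\in\cS^{2s-1/2}$ for $l\ge1$. Since $\{A,H_2\}=0$ and the coefficients of $\cT\sH-H_2$ belong to $\cZ\cap\cP^M$, the second argument also shows that the coefficients of $\cD$ belong to $\cP^{2s-1}$. All these statements hold with one exponent $\nu$, independent of $s$ and $b$. We now fix $\rho:=\max\{N,\nu+d+2\}$. By Lemma \ref{lem:tame},
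\begin{equation}\label{EA}
|E(v)-A(v)|\lesssim\e\|v\|_{s-1/4}^2\qquad\text{if }\|v\|_\rho\le\mathtt R\,.
\end{equation}
All components of every $E_l$ satisfy \eqref{hyp:transport}. For $E_0=\cN_s$ this follows from \eqref{psymbol}, and for $E_0=J_b$ from $N\ge1$.

\emph{Step 2: the time derivative.} Set $P_2:=H_2$. For $1\le k_0\le r$, Taylor's formula in $\e$ turns \eqref{scaled} into
\[
\pa_tv=-\ii\sum_{k=0}^{k_0-1}\e^k\nabla_{\bar v}P_{k+2}(v)+\e^{k_0}\big(\beta^{(k_0)}\cdot\nabla v+\beta_0^{(k_0)}\big)\,.
\]
Here $\beta^{(k_0)}$ and $\beta_0^{(k_0)}$ are smooth functions of $(\e,v(t,x))\in[0,1]\times\C$ which vanish for $v=0$, and $\beta^{(k_0)}$ is real. By Moser's composition estimate, their $H^{s'}$ norms are $\lesssim\|v\|_{s'}$ for $s'=\rho,s$, uniformly in $\e$. Using $k_0=r-l$ to differentiate $E_l$, we obtain
\[
\frac{d}{dt}E(v)=\sum_{l+k<r}\e^{l+k}\{E_l,P_{k+2}\}(v)+\e^r\sum_{l=0}^{r-1}dE_l(v)\big[\beta^{(r-l)}\cdot\nabla v+\beta^{(r-l)}_0\big]\,.
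\]
The first sum is the bracket $\{\cT^{-1}A,\sH\}$ computed in $\cP[\e]/(\e^r)$. Since $\cT$ is an automorphism, it equals $\cD(v)$. The second term is $O(\e^r\|v\|_s^2)$ by Lemma \ref{lem:transport}. Integrating in time and using \eqref{EA}, we get \eqref{energy}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm1}}]
Cases (i)--(iii) are verified in Lemma \ref{lem:linear}. Assume $({\rm NR}_r)$. Take $\cT$ from Proposition \ref{prop:BNF} and $\rho$ from Proposition \ref{prop:energy}. All the $Z_l$ are supported on trivial multi-indices, so $\cD=0$ for every choice of $A$. We consider $t\ge0$.

Suppose first that $u_0\ne0$ is smooth, and let $v=u/\e$, so that $\|v(0)\|_\rho=1$. Choose $C_1\ge1$ with $C_1^{-1}\|v\|_\rho^2\le\cN_\rho(v)\le C_1\|v\|_\rho^2$, and set $\mathtt R:=2C_1$. As long as $\|v\|_\rho\le\mathtt R$, estimate \eqref{energy} with $A=\cN_\rho$ gives
\[
\|v(t)\|_\rho^2\le C_1^2+C(\e+\e^rt)\,.
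\]
If $\e_0$ and $\mathtt c$ are small, the right-hand side is at most $2C_1^2<\mathtt R^2$ for $t\le\mathtt c\e^{-r}$. By continuity and Section \ref{sec:cauchy}, the solution exists, is smooth, and satisfies $\|v\|_\rho\le\mathtt R$ up to the time $\mathtt c\e^{-r}$.

Now let $s\ge\rho$. By \eqref{energy} with $A=\cN_s$,
\[
\|v(t)\|_s^2\le C_s\Big(\|v(0)\|_s^2+\|v(t)\|_{s-1/4}^2+\e^r\int_0^t\|v(t')\|_s^2\,dt'\Big)\,.
\]
By interpolation, $C_s\|v(t)\|_{s-1/4}^2\le\frac12\|v(t)\|_s^2+C_s'\|v(t)\|_0^2$. Also $\|v(t)\|_0\le\mathtt R\le\mathtt R\|v(0)\|_s$. Gronwall's lemma now gives \eqref{est1}, with no further smallness condition on $\e$. To obtain \eqref{est2}, fix $t$ and apply \eqref{energy} with $A=J_b$, where $b_j=\pm\la j\ra^{2(s-\rho)}$ has the sign of $I_j(v(t))-I_j(v(0))$.

For $u_0\in H^s$, apply this to the Fourier truncations of $u_0$, whose norms do not exceed those of $u_0$. By Section \ref{sec:cauchy}, the corresponding solutions converge in $L^2$ to $u(t)$ for every $t\le T$ in the interval of existence of $u$. By Fatou's lemma $u$ satisfies \eqref{est1} and \eqref{est2} there. Hence it extends to $[0,T]$.
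\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm2}}]
We take $m$ as in Lemma \ref{lem:twist} and $\mathcal G$ as in Definition \ref{def:G}. Property (a) is Lemma \ref{lem:prob}. It suffices to prove (b) on the interval $0\le t\le\e^{1-r}$ for every integer $r\ge3$; negative times are treated in the same way.

Apply Proposition \ref{prop:mod} with $q:=5r+2$. Take $\rho$ from Proposition \ref{prop:energy}, and let $s\ge2\rho$ be arbitrary. From here on constants may depend on $\phi$. For every choice of $A$ we have $\{A,\cT\sH\}=\sum\e^l\{A,\mathcal E_l\}$. Each coefficient $\cD_l$ of $\cD$ is a combination of terms obtained from some $\mathcal E_{l'}$ by at most $r$ brackets. So it is $(4r+2)$-flat.

Let $v$ solve \eqref{scaled} with $v(0)=\phi$. Choose $C_1\ge1$ with $C_1^{-1}\|v\|_s^2\le\cN_s(v)\le C_1\|v\|_s^2$. Consider the largest subinterval $[0,t_*]$ of $[0,\e^{1-r}]$ on which the solution exists and
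\begin{equation}\label{boot}
\begin{gathered}
\|v(t)\|_s\le\mathtt R:=C_1\|\phi\|_s+1\,,\\
Y(t):=\sum_j\la j\ra^{2(s-\rho)}|I_j(v(t))-I_j(\phi)|\le\e^{1/2}\,.
\end{gathered}
\end{equation}
For $t\le t_*$, let $z\in\T_\phi$ have Fourier coefficients with the same arguments as those of $v(t)$. Then $|\widehat v(j)-\widehat z(j)|^2\le|I_j(v)-I_j(\phi)|$. Since $s-\rho\ge\rho$,
\[
\|v-z\|_\rho\le\e^{1/4}\,,\qquad\|z\|_s+\|v-z\|_s\le3\mathtt R\,.
\]
Expand $\cD_l(z+(v-z))$ multilinearly. By flatness, the terms with fewer than $4r+2$ factors $v-z$ add up to zero. We bound each remaining term by Lemma \ref{lem:tame}, which puts only two factors in $H^s$ and all the others in $H^\rho$. This gives
\[
|\cD(v)|\lesssim\|v-z\|_\rho^{4r}\le\e^r\,,
\]
uniformly in $b$. Therefore \eqref{energy} yields $|A(v(t))-A(\phi)|\lesssim\e+\e^rt\lesssim\e$ on $[0,t_*]$. Taking $A=\cN_s$, and $A=J_b$ with suitable signs, we find
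\[
\|v(t)\|_s^2\le C_1^2\|\phi\|_s^2+C\e\,,\qquad Y(t)\le C\e\,.
\]
For small $\e$ both inequalities in \eqref{boot} are thus strict, so $t_*=\e^{1-r}$. As $s$ is arbitrary, the bound $Y\le C\e$ gives \eqref{est3}.
\end{proof}

\appendix
\section{Non-resonance conditions}\label{app}

\subsection{The linear frequencies}
Besides \eqref{DG} we use the following condition: for some $c,\tau>0$,
\begin{equation}\label{Dm}
|\tr(GS)+km|\ge c\,(|S|+|k|)^{-\tau}
\end{equation}
for all symmetric integer matrices $S$ and all $k\in\Z\setminus\{0\}$.

\begin{lemma}\label{lem:linear}
For every $G$, \eqref{Dm} holds for almost every $m$. For every $m>0$, \eqref{DG} and \eqref{Dm} hold for almost every $G$.

Let $V=0$. Then \eqref{Dm} implies $({\rm NR}_2)$, and that $\sum\s_i=0$ for every resonant $\ba$. Conditions \eqref{DG} and \eqref{Dm} together imply $({\rm NR}_4)$, and \eqref{weak} for every $r$.

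For $V$ as in Theorem \ref{thm1}(iii), almost surely $({\rm NR}_r)$ holds for every $r$.
\end{lemma}
\begin{proof}
In a bounded set of values of $m$, or of $G$, each inequality in \eqref{DG} or \eqref{Dm} fails on a set whose measure is at most a constant times its right-hand side. (When $m$ is fixed and $S=0$, \eqref{Dm} holds as soon as $c\le m$.) For $\tau$ large these measures add up to $O(c)$. Letting $c\to0$ proves the first two claims.

If $V=0$, then
\[
\Omega(\ba)=\tr(GS)+km\,,\qquad S=\sum\s_i\,\xi_i\xi_i^T\,,\qquad k=\sum\s_i\,,
\]
and $|S|\lesssim h^2$. So $|\Omega|\gtrsim h^{-2\tau}$ under \eqref{Dm} if $k\ne0$, which is always the case for odd $n$. The same bound holds under \eqref{DG} if $k=0$ and $S\ne0$. It remains to consider $n=4$ and $k=0$. We may take the signs $(+,+,-,-)$ and set $j_i=\s_i\xi_i$, so that $j_1+j_2=j_3+j_4$. Then $S=xy^T+yx^T$ with $x=j_1-j_3$ and $y=j_1-j_4$. This matrix vanishes only if $x=0$ or $y=0$, that is, if $\ba$ is trivial.

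Finally, let $V$ be random and $\ba\in\cM_n$ nontrivial. Some $\tn_j(\ba)$ with $\la j\ra\le h$ is a nonzero integer. Conditioning on all variables except $x_j$ gives $\mathbb P(|\Omega(\ba)|<ch^{-\tau})\le ch^{b-\tau}$. For $\tau$ large the sum over $\ba\in\cM_n$ is $O(c)$, and we let $c\to0$.
\end{proof}

\subsection{The modulated frequencies}
We place ourselves in the setting of Section \ref{sec:mod} and compute $\Gamma_{jk}$. Write $u_j=\widehat u(j)$. The coefficients of $P_3$ are symmetric and affine in the frequencies, and the frequencies sum to zero. Hence
\[
P_3=2\,{\rm Re}\Big(\frac{\tb_0}{6}\sum_{j+k+l=0}u_ju_ku_l+\frac12\sum_{j,k}\tb(j+k)\,u_ju_k\overline{u_{j+k}}\Big)
\]
for a constant $\tb_0\in\C$ and an affine function $\tb:\R^d\to\C$. The assumption on $Q$ in Theorem \ref{thm2} means that $\tb_0$ and $\tb$ are not both zero.

Let $j\ne k$ and $\ba=((j,+),(-j,-),(k,+),(-k,-))$. Then $\Gamma_{jk}$ is the derivative $\pa_{a_1}\pa_{a_2}\pa_{a_3}\pa_{a_4}$ of \eqref{quartic}. Let $\Gamma^0_{jk}$ be the contribution of $P_4$, which does not depend on $m$. Denote by $\mathtt T$ the third derivatives of $P_3$. In the notation of \eqref{contraction} we have $\Omega(\bb')=-\Omega(\bb)$, and the terms $(\cI,c)$ and $(\cI^c,\bar c)$ contribute equally. The Leibniz rule thus gives
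\[
\Gamma_{jk}=\Gamma_{jk}^0-\sum_{\cI=\{1,2\},\{1,3\},\{1,4\}}\ \sum_{\s=\pm1}\s\,\frac{\mathtt T_\bb\,\mathtt T_{\bb'}}{\Omega(\bb)}\,.
\]
Writing out the six terms, we find
\begin{equation}\label{twist}
\begin{aligned}
\Gamma_{jk}=\Gamma^0_{jk}&-\frac{2\,{\rm Re}\big(\tb(j)\overline{\tb(k)}\big)}{m}+\frac{|\tb(j+k)|^2}{m-2(j;k)}-\frac{|\tb_0|^2}{3m+2\big(|j|_g^2+|k|_g^2+(j;k)\big)}\\
&-\frac{|\tb(k)|^2}{m-2(j;k-j)}-\frac{|\tb(j)|^2}{m-2(k;j-k)}\,.
\end{aligned}
\end{equation}

The next lemma shows that each divisor $\Theta_\ba$ depends non-degenerately on one of finitely many low actions.

\begin{lemma}{\bf (Twist).}\label{lem:twist}
Let $G$ be Diophantine and $P_3\ne0$. Almost every $m>0$ satisfies \eqref{Dm} and has the following property. For every $n$ there are $c,\tau>0$ such that
\[
\max_{|k|\le10n}|C_k(\ba)|\ge c\,h(\ba)^{-\tau}\qquad\text{for all nontrivial }\ba\in\cM_n\text{ with }\textstyle\sum\s_i=0\,.
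\]
\end{lemma}
\begin{proof}
\emph{Step 1: an isolated pole.} Fix such an $\ba$, and let $\mathcal J:=\{j:\tn_j(\ba)\ne0\}$. Since $\sum\tn_j=0$, we have $2\le|\mathcal J|\le n$, so we can pick $j_0\in\mathcal J\setminus\{0\}$. Let $e$ be a coordinate vector; if $\tb$ is not constant, choose it so that $\tb$ is not constant in the direction $e$. We look for $k=te\notin\mathcal J$ with $t\in\{1,\dots,10n\}$.

By \eqref{twist}, as a function of $m$, $C_k(\ba)$ is a constant plus at most $4n+1$ simple fractions. Their poles are
\begin{equation}\label{poles}
0\,,\quad2(j;k)\,,\quad2(j;k-j)\,,\quad2(k;j-k)\,,\quad-\tfrac23\big(|j|_g^2+|k|_g^2+(j;k)\big)\,,\qquad j\in\mathcal J\,.
\end{equation}
These are polynomials in $t$ of degree at most $2$. By \eqref{DG}, $(x;y)\ne0$ for all nonzero $x,y\in\Z^d$.

Suppose $\tb\not\equiv0$, and single out the pole $m_0:=2t(j_0;e)$. As a polynomial in $t$ it differs from all the other entries of \eqref{poles}. Indeed, it is not zero. It differs from $2t(j;e)$ for $j\ne j_0$. It could equal $2t(j;e)-2|j|_g^2$ only for $j=0$, when the latter is zero. The remaining entries have degree $2$. The numerator of its fraction is $\tn_{j_0}|\tb(j_0+te)|^2$. For all but at most one integer $t$, this is bounded away from zero by a constant depending only on $\tb$.

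Suppose instead $\tb\equiv0$, so that $\tb_0\ne0$. Only the last family in \eqref{poles} occurs. Its members are distinct polynomials in $t$, because the numbers $(j;e)$ are distinct. We let $m_0$ be the member with $j=j_0$; the residue of its fraction is $-\tn_{j_0}|\tb_0|^2/3$.

In both cases we have to avoid at most $n+1+2\cdot4n<10n$ values of $t$. So there is $k$ with $|k|\le10n$, independent of $m$, such that $m_0$ differs from all the other poles and has a residue of modulus $\gtrsim1$. The difference of two poles has the form $\frac13\tr(GS)$, with $S$ a symmetric integer matrix and $|S|\lesssim h^2$. By \eqref{DG}, the other poles are at distance $\gtrsim h^{-\tau_0}$ from $m_0$, for some $\tau_0=\tau_0(G)$.

\emph{Step 2: measure estimate.} Write $C_k(\ba)=\mathtt p(m)/\mathtt q(m)$, where $\mathtt q$ is the product of the monic denominators of the simple fractions. Both polynomials have degree at most $n_1:=4n+1$. By Step 1, $|\mathtt p(m_0)|\gtrsim h^{-n_1\tau_0}$. Fix $m_*>0$, and let $J$ be an interval of length $O(h^2)$ containing $m_0$ and $(0,m_*)$. On $J$ we have $|\mathtt q|\lesssim h^{2n_1}$.

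The Remez inequality \cite[\S5.1]{BE} states that $\sup_J|\mathtt p|\le(4|J|/|U|)^{n_1}\sup_U|\mathtt p|$ for every $U\subset J$ of positive measure. Applying it to $U=\{m\in(0,m_*):|C_k(\ba)|\le\lambda\}$, we get
\[
|U|\lesssim h^{4+\tau_0}\lambda^{1/n_1}\,.
\]
Take $\lambda=ch^{-\tau}$ with $\tau$ large. The sum of these measures over $\ba\in\cM_n$ is then $O(c^{1/n_1})$. Let $c\to0$, and take the union of the exceptional null sets over integers $n$ and $m_*$.
\end{proof}

\begin{lemma}\label{lem:prob}
For $m$ as in Lemma \ref{lem:twist}, the set $\mathcal G$ has property (a) of Theorem \ref{thm2}.
\end{lemma}
\begin{proof}
Fix $n$, and fix rapidly decreasing values of $\widehat\phi(k)$ for $|k|>10n$. By \eqref{Theta}, $\Theta_\ba(\phi)$ is an affine function of the finitely many variables $(I_k)_{|k|\le10n}$. Let $\ba\in\cM_n$ be resonant and nontrivial. Then $\sum\s_i=0$ by Lemma \ref{lem:linear}, so by Lemma \ref{lem:twist} one slope of this affine function has modulus $\gtrsim h^{-\tau}$. In any bounded box, the set $\{|\Theta_\ba|<c'h^{-\tau'}\}$ therefore has measure $O(c'h^{\tau-\tau'})$. For $\tau'$ large the sum over $\ba$ is $O(c')$.

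Letting $c'\to0$, we see that the condition of Definition \ref{def:G} for this $n$ holds for Lebesgue almost every $(I_k)_{|k|\le10n}$. Hence it holds for Lebesgue almost every $(\widehat\phi(k))_{|k|\le10n}$. By independence and Fubini's theorem it holds almost surely. It remains to intersect over $n$.
\end{proof}

\end{document}
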